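\documentclass[a4paper]{amsart}
\usepackage{amssymb,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ini}{\operatorname{in}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Err}{\operatorname{Err}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cL}{\mathcal{L}}

\begin{document}
\title[Convolutions of convex bodies]{A convolution of planar convex bodies determines all its factors, up to regrouping the sides of parallelograms}
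\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The cross covariogram of convex bodies $K$ and $L$ is the convolution $\one_K*\one_{-L}$. Bianchi showed that it determines a pair of convex polygons, apart from certain pairs of parallelograms, and also a pair of sufficiently smooth planar bodies. We prove that the convolution of \emph{any number of arbitrary} planar convex bodies determines all of them up to translations and order. The only ambiguity is the way in which the sides of the parallelograms among them are paired. We also treat higher dimensions. A convolution of $m$ bodies of class $C^2_+$ in $\R^3$ determines its factors among all $m$-tuples of convex bodies. In every dimension the same holds for $C^2$ bodies with pairwise non-homothetic difference bodies.
\end{abstract}
\maketitle

\section{Introduction}
Let $K$ and $L$ be convex bodies in $\R^n$, $n\geq2$, and let $|\cdot|$ denote volume. Their \emph{cross covariogram} is
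\[
g_{K,L}(x)=|K\cap(L+x)|=(\one_K*\one_{-L})(x).
\]
The pairs $(K+x,L+x)$ and $(-L+x,-K+x)$, called the \emph{trivial associates} of $(K,L)$, have the same cross covariogram as $(K,L)$. Bianchi~\cite{Bcross} posed the following question.
\smallskip

\textbf{Cross covariogram problem.} \emph{Are two pairs of convex bodies with the same cross covariogram necessarily trivial associates?}
\smallskip

For pairs of the form $(K,K)$ this is Matheron's covariogram problem. Its answer is positive in the plane (Averkov and Bianchi~\cite{AB}), for polytopes in $\R^3$ and within a class of smooth bodies in $\R^n$ (Bianchi~\cite{B3d,Bsmooth}), and for all bodies in $\R^3$ (Liu, Lu, Sun and Yang~\cite{LLSY}). It is negative for $n\geq4$, because of Cartesian products~\cite{B05}.

For two unrelated bodies we know of two results, both planar. The main theorem of~\cite{Bcross} states that a pair of convex polygons is determined unless it belongs to one of two explicit families of pairs of parallelograms. Theorem~6.3 of~\cite{Bsmooth} gives uniqueness when all four bodies are of class $C^8_+$. We consider a more general question.
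\smallskip

\textbf{Factorization problem.} \emph{Does $\one_{K_1}*\dots*\one_{K_m}$ determine the convex bodies $K_1,\dots,K_m$, up to translations and order?}
\smallskip

Our main result answers it completely in the plane. If $I$ and $J$ are segments and $I+J$ is a parallelogram, we call $I$ and $J$, taken up to translation, its \emph{sides}. Lists are unordered and may contain repetitions.

\begin{theorem}\label{main}
Let $K_1,\dots,K_m$ and $K'_1,\dots,K'_{m'}$ be planar convex bodies. The identity $\one_{K_1}*\dots*\one_{K_m}=\one_{K'_1}*\dots*\one_{K'_{m'}}$ holds if and only if:
\begin{enumerate}
\item the members of the two lists that are not parallelograms are the same, up to translations;
\item the parallelograms of the two lists have, altogether, the same list of sides;
\item $\sum K_j=\sum K_j'$ and $\prod|K_j|=\prod|K_j'|$.
\end{enumerate}
In that case $m=m'$. If at most one $K_j$ is a parallelogram, the two lists agree up to translations.
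\end{theorem}

For $m=2$ this removes the hypothesis that the bodies are polygons from the theorem of~\cite{Bcross}, and no new exceptions appear. It also contains the theorem of~\cite{AB}, which we do not use.

Theorem~\ref{main} expresses a unique factorization property of uniform distributions. Call a planar set \emph{prime} if it is a non-degenerate segment, or a convex body other than a parallelogram.

\begin{theorem}\label{primes}
The law of a sum of independent random vectors, each uniformly distributed on a prime set, determines the list of these sets up to translations.
\end{theorem}

As a consequence, the symmetry criterion proved in~\cite{Bcross} for two polygons extends as follows.

\begin{corollary}\label{symmetry}
A convolution $\one_{K_1}*\dots*\one_{K_m}$ of planar convex bodies is symmetric about some point if and only if those $K_j$ that are not centrally symmetric can be split into pairs of the form $(K,-K+x)$.
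\end{corollary}

In higher dimensions we need curvature. Call $K$ \emph{curved} if the absolutely continuous part of its surface area measure has almost everywhere positive density. Every convex body with $C^2$ boundary is curved, because it has a ball as a Minkowski summand. We write $w_K$ for the width function of $K$.

\begin{theorem}\label{higher}
Let $K_1,\dots,K_m$ be curved convex bodies in $\R^n$, and let $K'_1,\dots,K'_m$ be arbitrary convex bodies with $\one_{K_1}*\dots*\one_{K_m}=\one_{K'_1}*\dots*\one_{K'_m}$. After a reordering, $w_{K'_j}=w_{K_j}$ for every $j$, and $K_j'$ is a translate of $K_j$ in each of the following cases:
\begin{enumerate}
\item\label{h1} none of the ratios $w_{K_l}/w_{K_j}$, $l\neq j$, is a rational constant;
\item\label{h2} $K_1,\dots,K_m$ are of class $C^2_+$ and $n=3$;
\item\label{h3} $K_1,\dots,K_m$ are of class $C^2_+$ and $K_j$ is centrally symmetric.
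\end{enumerate}
\end{theorem}

Thus the cross covariogram determines every pair of $C^2_+$ bodies in $\R^3$, among all pairs of convex bodies. In $\R^n$ it determines every pair of curved bodies whose difference bodies are not homothetic.

The natural conjecture in $\R^n$ is that Theorem~\ref{primes} holds with ``prime'' meaning ``not a direct sum of two lower dimensional convex sets''. We prove this only for $n=2$. For $n\geq3$ we cannot handle general bodies, and for $n\geq4$ we cannot in general handle even smooth bodies whose widths have a constant rational ratio.

The proofs study the zeros of the Laplace transform of $\one_K$ on complex lines spanned by real vectors. For smooth bodies Kobayashi~\cite{Ko} showed that the large zeros form analytic sheets. The idea of following such sheets in order to decide to which body a zero belongs is due to Bianchi~\cite{Bsmooth}. Common divisors of these transforms are also the starting point of~\cite{LLSY}.

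Section~\ref{sec_polygons} treats polygons algebraically. Section~\ref{sec_zeros} shows that the sheets exist for every other planar body, with no regularity assumption. The lemma of Section~\ref{sec_crucial} distinguishes two bodies of equal widths, even when their curvature measures are singular. Theorems~\ref{main} and~\ref{primes} and Corollary~\ref{symmetry} are proved in Section~\ref{sec_main}, and Theorem~\ref{higher} in Section~\ref{sec_higher}.

\section{Definitions, notations and preliminaries}\label{sec_prelim}
For convex geometry we refer to~\cite{Sc}. The support function, difference body and surface area measure of $K$ are $h_K$, $DK=K-K$ and $S_K$. Thus $w_K=h_{DK}$. The face of $K$ with outer normal $u$ is $K_u$. The class $C^2_+$ consists of the bodies with $C^2$ boundary and positive Gauss curvature.

For a convex body $C$ put
\[
F_C(\zeta)=\int_Ce^{\zeta\cdot x}\,dx,\qquad \zeta\in\C^n.
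\]
For a segment we integrate with respect to length. An identity between convolutions gives a \emph{relation}
\begin{equation}\label{relation}
\prod_jF_{C_j}(\zeta)^{q_j}=ce^{a\cdot\zeta},\qquad q_j\in\Z,\quad c>0,\quad a\in\R^n.
\end{equation}
For real $u$, classical theorems of Titchmarsh and Cartwright~\cite{Le} say that the zeros $s_k$ of $s\mapsto F_C(su)$ satisfy
\begin{equation}\label{count}
\#\{k:|s_k|\leq t\}=w_C(u)t/\pi+o(t),\qquad\sum_k|\re(1/s_k)|<\infty.
\end{equation}

A \emph{factor} of $F_C$ is a divisor $\cX$ on $\C^n$, invariant under complex conjugation, with $0\leq\cX\leq\dv F_C$. The \emph{common factor} of $F_C$ and $F_{C'}$ is the minimum of their divisors. Let $N_\cX(u,t)$ count, with multiplicity, the points $su$ of $\cX$ with $|s|\leq t$, and put
\[
d_\cX(u,T)=\frac{\pi}{\log T}\int_1^TN_\cX(u,t)\,\frac{dt}{t^2}.
\]
We call $\cX$ \emph{negligible} if $d_\cX(u,T)\to0$ as $T\to\infty$, for every $u\in S^{n-1}$.

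\begin{lemma}\label{factors}
Let $\dv F_C=\cX+\cY$, where $\cX$ and $\cY$ are factors. Every sequence $T_k\to\infty$ has a subsequence for which there are compact convex sets $C_\cX$ and $C_\cY$, with $C_\cX+C_\cY$ a translate of $C$, such that
\[
d_\cX(u,T_k)\to w_{C_\cX}(u),\quad d_\cY(u,T_k)\to w_{C_\cY}(u)\quad\text{for every }u\in S^{n-1}.
\]
The set $C_\cX$ depends only on $\cX$ and on the subsequence.
\end{lemma}

\begin{proof}
By the theorem of Lelong and Stoll~\cite[Ch.~3]{LG}, $\cX$ is the divisor of an entire function $A$ of order at most one. The conditions $A(0)=1$ and $\nabla A(0)=0$ make $A$ unique, and hence real on $\R^n$. For real $u$ the zeros of $A(su)$ are symmetric under conjugation. So \eqref{count} and Lindel\"of's theorem~\cite{Le} show that $A(su)$ has finite exponential type. By Baire's theorem, the homogeneous Taylor polynomials of $A$ satisfy $|A_k|\leq c^k/k!$ on some cap of $S^{n-1}$. By the Bernstein--Walsh inequality they do so, with a larger $c$, on the unit ball of $\C^n$. Hence $\log|A(\zeta)|\leq c|\zeta|$. (This bound is also proved in~\cite[Lemma~2.2]{LLSY}.) Define $B$ from $\cY$ in the same way, and translate $C$ so that $F_C=F_C(0)AB$.

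We use standard compactness properties of plurisubharmonic functions~\cite{Ho}. The functions
\[
v^A_T(\zeta)=\frac1{\log T}\int_1^T\log|A(t\zeta)|\,\frac{dt}{t^2}
\]
are plurisubharmonic, vanish at $0$ and are at most $c|\zeta|$. Along a subsequence, $v^A_T$ and $v^B_T$ converge in $L^1_{\rm loc}$ to plurisubharmonic functions $v^A$ and $v^B$. These are positively homogeneous, invariant under conjugation, and satisfy $v^A+v^B\leq h_C(\re\zeta)$.

Fix a real $u$. We have $t^{-1}\log|F_C(tsu)|\to h_C(u\re s)$ in $L^1_{\rm loc}(\C)$. Indeed, every limit is at most $h_C(u\re s)$, with equality at $s=\pm1$, and the maximum principle applies. By Hartogs' lemma, every limit of the restrictions of $v_T^A$ to $\C u$ is at most $v^A$, and likewise for $B$. So the restrictions converge to $v^A$ and $v^B$, and $v^A(su)+v^B(su)=h_C(u\re s)$. Therefore $v^A(su)$ is harmonic for $\re s\neq0$. Homogeneity and symmetry give
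\begin{equation}\label{online}
v^A(su)=v^A(u\re s).
\end{equation}

In particular $v^A=0$ on $\ii\R^n$. By upper semicontinuity, $\limsup_{t\to\infty}v^A(t\xi+\ii\eta)/t\leq v^A(\xi)$. The Phragm\'en--Lindel\"of principle, applied to $s\mapsto v^A(s\xi+\ii\eta)$, gives $v^A(\xi+\ii\eta)\leq v^A(\xi)$. Thus $v^A(\xi)=\sup_\eta v^A(\xi+\ii\eta)$, which is convex by the three lines theorem. It is therefore the support function of a set $C_\cX$. Define $C_\cY$ likewise. Jensen's formula and \eqref{online} give the limits.
\end{proof}

\section{The factorization problem for polygons}\label{sec_polygons}
Let $P$ be a convex polygon with vertices $x_j$ in counterclockwise order and edges $e_j=x_{j+1}-x_j$. Green's formula gives
\[
F_P(\zeta)=\sum_jc_j(\zeta)e^{\zeta\cdot x_j},\qquad c_j(\zeta)=-\frac{\det(e_{j-1},e_j)}{(e_{j-1}\cdot\zeta)(e_j\cdot\zeta)}.
\]
Let $\Bbbk=\C(\zeta_1,\zeta_2)$, and let $\Gamma\subset\R^2$ be any finitely generated group containing the vertices. The group algebra $\Bbbk[\Gamma]$ is a ring of Laurent polynomials, so it has unique factorization and its units are the monomials. Put $\Phi_P=\sum c_jX^{x_j}\in\Bbbk[\Gamma]$. The \emph{Newton polygon} $N(G)\subset\R^2$ is the convex hull of the exponents of $G$. As in Ostrowski's method, we use $N(GH)=N(G)+N(H)$.

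\begin{lemma}\label{eisenstein}
Work over any field of characteristic zero. Let $0\neq e\in\Gamma$, $l=\R e$ and $y\in\Gamma\setminus l$. Let $g\neq0$ have its exponents in $l$, with $N(g)$ shorter than $e$. In any factorization of $X^e-1+X^yg$ into two factors, one factor is a monomial times a common divisor of $X^e-1$ and $g$.
\end{lemma}

\begin{proof}
Write $\Gamma=(\Gamma\cap l)\oplus\Gamma'$ and $y=y_0+ky'$, with $k>0$ and $y'$ primitive in $\Gamma'$. The Newton polytope in the variables of $\Gamma'$ is a segment. So, up to monomials, both factors are polynomials in $Y=X^{y'}$ with coefficients supported in $l$. The polynomial $X^e-1$ is square-free and does not divide $g$. By Eisenstein's criterion one factor has degree zero in $Y$.
\end{proof}

\begin{lemma}\label{irreducible}
If $P$ is not a parallelogram, then $\Phi_P$ is irreducible.
\end{lemma}

\begin{proof}
Suppose that $\Phi_P=GH$ and that neither factor is a unit.

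\emph{Step 1. Neither $N(G)$ nor $N(H)$ is a segment.} Suppose $N(H)$ is a segment, which we take to be horizontal. Then $H$ divides the part of $\Phi_P$ supported on each horizontal line. So each horizontal line through a vertex contains two vertices, a left one $x_L$ and a right one $x_R$, and the binomials $c_LX^{x_L}+c_RX^{x_R}$ have a common factor. It follows that the chords $x_R-x_L$ are commensurable, and that the divisors of the rational functions $c_L/c_R$ are proportional to the lengths of the chords.

Let $[a]$ be the divisor of $a\zeta_1+\zeta_2$. Let $(a_0,1)$ and $(b_0,1)$ be the directions of the left and right edges that leave the lowest level. Let $t>0$ be the ratio of the second chord to the lowest one. If the second level is not the top, the next edges have directions $(a_1,1)$ and $(b_1,1)$ with $a_1>a_0$ and $b_1<b_0$, and
\[
[b_1]-[a_1]=(t-1)([b_0]-[a_0]).
\]
If both sides are non-zero, then $t=2$ and $b_1=b_0$, which is false. If both vanish, then $a_1=b_1$, so $a_0<b_0$ and $t=1$. But $a_0<b_0$ implies $t>1$. Hence the second level is the top, and $(t-1)([b_0]-[a_0])=0$. This makes $P$ a parallelogram, a contradiction.

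Now fix an edge $e=e_j$ with outer unit normal $u$. For $a\in\Bbbk$ let $\nu(a)$ be its order along $\{e\cdot\zeta=0\}$. Its leading coefficient is the restriction of $a/(e\cdot\zeta)^{\nu(a)}$ to $\zeta=su$, an element of $\C(s)$. For $\xi\in\R^2$, the initial form $\ini_\xi(\sum a_xX^x)$ keeps the terms that minimize $\nu(a_x)-\xi\cdot x$ and replaces each $a_x$ by its leading coefficient. Initial forms are multiplicative.

In $\Phi_P$ we have $\nu=-1$ at the endpoints of the edges parallel to $e$, and $\nu=0$ at the other vertices. An edge $e_k$ parallel to $e$ contributes $(|e|/s)X^{x_k}(X^{e_k}-1)$ to $\ini_0\Phi_P$. The leading coefficients at the other vertices with both adjacent edges pointing the same way along $u$ are negative multiples of $s^{-2}$.

\emph{Step 2. $P$ is centrally symmetric.} Otherwise we can choose $e$ longer than $P_{-u}$. Take $\xi=0$ if $P_{-u}$ is an edge, and $\xi=-u/w_P(u)$ if it is a vertex. Then $\ini_\xi\Phi_P$ consists of the terms on $P_u$ and $P_{-u}$. By Lemma~\ref{eisenstein}, one of $\ini_\xi G$, $\ini_\xi H$ has the full width $w_P(u)$ in direction $u$. So one of $N(G)$, $N(H)$ has width zero in that direction, contrary to Step~1.

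\emph{Step 3.} Now $P$ has $2k$ edges, with $k\geq3$. Let $\Gamma_0$ be the group they generate. Up to a monomial, $\ini_0\Phi_P=(X^e-1)(X^d-1)$, where $d$ is the sum of the $k-1$ edges between $-e$ and $e$. We show that $d\in2\Gamma_0$.

The parallelogram $N(\ini_0\Phi_P)$ has width $w_P(u)$. So $N(\ini_0G)$ and $N(\ini_0H)$ have the same widths in direction $u$ as $N(G)$ and $N(H)$, and these are positive. Being summands of the parallelogram, both have a side parallel to $d$.

Let $v$ be a normal to $d$. Since $k\geq3$, the face $P_v$ lies strictly outside the parallelogram and is shorter than $d$. For $t$ in an interval $(0,t_*)$, the form $\ini_{tv}\Phi_P$ is a monomial times $X^d-1$. At $t=t_*$ the terms on $P_v$ enter. On $(0,t_*)$ the initial forms of $G$ and $H$ are constant and are not monomials, and their terms persist at $t_*$. By Lemma~\ref{eisenstein}, $X^d-1$ has a non-trivial common factor with the part of $\ini_{t_*v}\Phi_P$ on $P_v$.

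Thus $P_v$ is an edge $e'$, which we orient like $d$, and that part is a monomial times $X^{e'}+c$ with $c>0$. The common factor forces $d=q\epsilon$ and $e'=p\epsilon$ with coprime positive integers $p,q$. It also gives a number $\omega$ with $\omega^q=1$ and $\omega^p=-c$. Hence $c=1$ and $q$ is even. Since $\epsilon\in\Z d+\Z e'\subset\Gamma_0$, we get $d\in2\Gamma_0$.

As $e$ was arbitrary, every edge is congruent to $e_1+\dots+e_k$ modulo $2\Gamma_0$. So $\Gamma_0/2\Gamma_0$ is cyclic. This is impossible, because $\Gamma_0$ is free of rank at least two.
\end{proof}

\begin{proposition}\label{polygons}
If \eqref{relation} holds for prime polygons and segments, no two of which are translates, then all $q_j$ vanish.
\end{proposition}

\begin{proof}
Distinct exponentials are linearly independent over $\Bbbk$. So \eqref{relation} is an identity in the fraction field of a suitable $\Bbbk[\Gamma]$. A segment with edge vector $e$ contributes $X^e-1$, up to a unit. The irreducible element $\Phi_P$ has Newton polygon $P$, so it divides none of the other elements. Hence the exponents of the polygons vanish. If segments with $q_j\neq0$ remain, let $e=k\epsilon$ be a longest one, with $\epsilon$ primitive in $\Gamma$. Then $X^\epsilon-e^{2\pi\ii/k}$ divides $X^e-1$ and none of the other binomials, a contradiction.
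\end{proof}

\section{The zeros for planar bodies that are not polygons}\label{sec_zeros}
In this section $K$ is a planar convex body that is not a polygon. For $u\neq0$ put $w=w_K(u)$. Let $\ell_u$ be the density of the image of area on $K$ under $x\mapsto h_K(u)-x\cdot u$. It is concave on $[0,w]$. Let $\ell^*$ be its maximum, first attained at $b_u$. Then $b_u+b_{-u}\leq w$.

Put $\ell^\uparrow_u(t)=\ell_u(\min\{t,b_u\})$ for $t\geq0$ and $\ell_u^\uparrow(t)=0$ for $t<0$. Let $\mu_u$ be the measure $-(\ell_u^\uparrow)''$ on $(0,\infty)$, and define
\begin{equation}\label{defE}
E(s,u)=s\int_{[0,\infty)}e^{-st}\,d\ell_u^\uparrow(t)=\ell_u(0)s+\int(1-e^{-st})\,d\mu_u(t).
\end{equation}
Write $E_\pm=E(\cdot,\pm u)$ and $s=\sigma+\ii\tau$. Integration by parts gives
\begin{equation}\label{defG}
G(s):=s^2e^{sh_K(-u)}F_K(su)=e^{sw}E_+(s)+E_-(-s).
\end{equation}
We have $\ell_u(0)+\int t\,d\mu_u=\ell^*$, and $\mu_u$ is supported in $(0,b_u]$. Hence, for $\sigma>0$,
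\begin{equation}\label{Ebounds}
\begin{gathered}
|E_\pm(s)|\geq E_\pm(\sigma)\geq\ell^*\sigma e^{-\sigma b_{\pm u}},\qquad |E_\pm'(-s)|\leq\ell^*e^{\sigma b_{\pm u}},\\
|E_\pm'(s)|\leq E_\pm'(\sigma)\leq\min\{\ell^*,E_\pm(\sigma)/\sigma\}.
\end{gathered}
\end{equation}

The next lemma is in the spirit of P\'olya's localization of the zeros of finite Fourier transforms~\cite{Po}; see also~\cite{Se}.

\begin{lemma}\label{strips}
For each $k\geq1$, the function $F_K(su)$ has exactly one zero $z_k(u)$ in the strip $2\pi k<w\im s<2\pi(k+1)$. This zero is simple and is real analytic in $u$. The only other zeros are the conjugates of the $z_k(u)$.
\end{lemma}

\begin{proof}
Let $\tau w\in2\pi\Z\setminus\{0\}$. For every real $\sigma$,
\[
\re E(s,u)-E(\sigma,u)=\int e^{-\sigma t}(1-\cos\tau t)\,d\mu_u(t)\geq0.
\]
Since $K$ is not a polygon, one of $\mu_u$, $\mu_{-u}$ has infinite support. So \eqref{defG} gives $\re G(s)>G(\sigma)\geq0$.

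For bounded $\tau$, the ratio $G(s)/G(\sigma)$ tends uniformly to $e^{\ii\tau w}$ as $\sigma\to+\infty$, and to $1$ as $\sigma\to-\infty$. This is because the integral defining $F_K(su)$ concentrates at the corresponding supporting line. By the argument principle, $G$ has one zero in each strip. It has two zeros in $|\tau|w<2\pi$, both at the origin. Analyticity follows from the implicit function theorem.
\end{proof}

We call the closed curve $\gamma=\{z_k(u)u:u\in S^1\}$ the $k$-th \emph{sheet} of $K$, and write $z_\gamma=z_k$. An entire function vanishes either on all of $\gamma$ or at finitely many of its points. Suppose $F_{K'}$ vanishes on $\gamma$ and $K'$ is not a polygon. By continuity and Lemma~\ref{strips}, $\gamma$ is then a sheet of $K'$.

\begin{lemma}\label{progression}
Let $u_\nu$ lie in a compact subset of $\R^2\setminus\{0\}$. Let $k_\nu\to\infty$, $s_\nu=z_{k_\nu}(u_\nu)$, and let $\tau_\nu=\im s_\nu+O(1)$ be real. Assume that
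\begin{equation}\label{large}
|E(\ii\tau_\nu,u_\nu)|+|E(\ii\tau_\nu,-u_\nu)|\to\infty.
\end{equation}
Then, with $w_\nu=w_K(u_\nu)$:
\begin{enumerate}
\item\label{pr1} $w_\nu(z_{k_\nu+1}(u_\nu)-s_\nu)\to2\pi\ii$;
\item\label{pr2} the distance on the Riemann sphere between $-e^{w_\nu s_\nu}$ and the quotient $\overline{E(\ii\tau_\nu,-u_\nu)}/E(\ii\tau_\nu,u_\nu)$ tends to $0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We drop the index $\nu$ and pass to subsequences freely. Since $|E_\pm'|\leq\ell^*$ on the imaginary axis, we may assume $s=\sigma+\ii\tau$. Since $z_k(-u)=-\overline{z_k(u)}$, we may assume $\sigma\geq0$. Recall that $e^{sw}E_+(s)=-E_-(-s)$. We prove \eqref{pr2} together with
\begin{equation}\label{locallimit}
G(s+z)/E_-(-s)-(1-e^{zw})\to0\quad\text{locally uniformly in }z.
\end{equation}

If $\sigma$ is bounded, then $E_\pm(\pm(s+z))=E_\pm(\pm\ii\tau)+O(1)$. So both terms in \eqref{large} tend to infinity, and both assertions follow.

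Suppose $\sigma\to\infty$. By \eqref{Ebounds}, $|E_-(-s)|=e^{\sigma w}|E_+(s)|\geq\ell^*\sigma e^{\sigma b_{-u}}$. The derivative bounds in \eqref{Ebounds} then give
\[
E_\pm(\pm(s+z))=E_\pm(\pm s)(1+O(1/\sigma)),
\]
which proves \eqref{locallimit}. Integrating the same bounds horizontally, we get
\[
|E_+(\ii\tau)|\leq2|E_+(s)|=2e^{-\sigma w}|E_-(-s)|\leq2e^{-\sigma w}|E_-(-\ii\tau)|+2\ell^*/w.
\]
By \eqref{large}, both quantities in \eqref{pr2} tend to $\infty$.

By \eqref{locallimit} and Hurwitz's theorem, the zeros at bounded distance from $s$ are the points $s+2\pi\ii j/w+o(1)$, $j\in\Z$. The same is true around $s'=z_{k+1}(u)$. If $s'-s$ were unbounded, we would find about twice as many zeros as strips in a long range of strips. So $s'$ belongs to the progression around $s$. No zero has imaginary part between $\im s$ and $\im s'$, hence $j=1$.
\end{proof}

\begin{lemma}\label{density}
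Let $u\in\supp S_{DK}$ and $M>0$. The set of $\tau>0$ with $|E(\ii\tau,u)|+|E(\ii\tau,-u)|\leq M$ has density zero.
\end{lemma}

\begin{proof}
If $\ell_u(0)=0$ and $\mu_u$ is finite, then $\ell_u(t)=O(t)$, so $u$ is interior to a normal cone of $K$. This cannot happen for both $u$ and $-u$. Suppose it fails for $u$.

If $\ell_u(0)>0$, then $E(\ii\tau,u)\sim\ii\tau\ell_u(0)$. Otherwise $\mu_u$ is infinite. It then dominates finite measures $\mu'$ of arbitrarily large mass $M'$ whose atoms have mass at most $1$. By Wiener's lemma, the mean value of $|\widehat{\mu'}|^2$ is at most $M'$. Hence $\re E(\ii\tau,u)\geq M'-|\widehat{\mu'}(\tau)|\geq M'/2$, outside a set of upper density at most $4/M'$.
\end{proof}

\section{A crucial lemma}\label{sec_crucial}
The functions of this section describe the limits of $E$ under a blow-up of the boundary. Let $\psi:\R\to\R$ be convex and not affine, and assume
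\begin{equation}\label{growth}
m(N):=\psi''([-N,N])=O(N^2)\quad\text{as }N\to\infty.
\end{equation}
Let $\phi$ be its Legendre transform. It grows superlinearly, and it is finite on an interval $J$ with non-empty interior. For $a>0$ and $\tau>0$ put $\phi_a(y)=a\phi(y/a)$ and
\[
W_a(\tau,\eta)=\int_{aJ}e^{-\ii\tau(\phi_a(y)-\eta y)}\,dy.
\]
Put also $W_0=0$.

We use two facts. First, the set where $\phi_a'\in[\alpha,\beta]$ has length $a\psi''([\alpha,\beta])$. Second, by van der Corput's lemma, an interval on which $|\phi_a'-\eta|\geq d$ contributes $O(1/(\tau d))$ to the integral. Hence the truncations $W_a^N$ of the integral to $|y|\leq N$ converge to $W_a$ locally uniformly in $\eta$. Moreover, uniformly in $N$,
\begin{equation}\label{Wbound}
|W^N_a(\tau,\eta)|\leq C(1+\eta^2+1/\tau).
\end{equation}

For $t\geq0$, the interval $\{y:\phi_a(y)-\eta y+a\psi(\eta)\leq t\}$ has length
\begin{equation}\label{ellbar}
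\ell_{a,\eta}(t)=\sum_\pm\inf_{p>0}\frac{a\psi(\eta\pm p)-a\psi(\eta)+t}{p}.
\end{equation}
This function is concave, non-decreasing and $o(t)$ at infinity. Extending it by zero to $t<0$, we have
\begin{equation}\label{Wchord}
e^{-\ii\tau a\psi(\eta)}W_a(\tau,\eta)=\int_{[0,\infty)}e^{-\ii\tau t}\,d\ell_{a,\eta}(t).
\end{equation}
With the definition \eqref{ellbar}, this holds for $a=0$ too.

\begin{lemma}\label{crucial}
\begin{enumerate}
\item\label{cr1} If $a,\tau>0$, then $W_a(\tau,\cdot)$ has at most countably many zeros.
\item\label{cr2} Let $a,a'\in[0,\lambda]$ be distinct and let $|c|=1$. The set of $\tau>0$ such that
\begin{equation}\label{identity}
W_a\overline{W_{\lambda-a'}}=c\,W_{a'}\overline{W_{\lambda-a}}\quad\text{for every }\eta
\end{equation}
has measure zero.
\end{enumerate}
\end{lemma}

\begin{proof}
\eqref{cr1} As in \eqref{defE}, the real part of $\ii\tau$ times \eqref{Wchord} is $\int(1-\cos\tau t)\,d\mu$, where $\mu=-\ell_{a,\eta}''$ on $(0,\infty)$. The epigraph of $\phi_a$ has at least two extreme points, lying over points $y_1\neq y_2$. The values of $\phi_a(y)-\eta y+a\psi(\eta)$ at $y_1$ and $y_2$ belong to $\{0\}\cup\supp\mu$. So $W_a(\tau,\eta)=0$ implies
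\[
\tau\bigl(\phi_a(y_1)-\phi_a(y_2)-\eta(y_1-y_2)\bigr)\in2\pi\Z.
\]

\eqref{cr2} We may assume $a<a'$. Put $b=\lambda-a'$ and $b'=\lambda-a$, so that $b<b'$ and $\delta:=b-a=b'-a'$. If $a=0$ or $b=0$, then \eqref{identity} contradicts \eqref{cr1}. So assume $a,b>0$. Conjugating \eqref{identity} exchanges $(a,a')$ with $(b,b')$, so we may assume $\delta\geq0$.

\emph{Case $\delta>0$.} Choose a smooth $\chi\geq0$, not identically zero, with compact support in the interior of $-\delta J$. For $\re s\geq0$ put
\[
\cL_N(s)=\iint\chi(y-y')\,e^{-s(\phi_a(y)-\phi_b(y'))}\,dy\,dy',
\]
where $y\in aJ$, $y'\in bJ$ and $|y|,|y'|\leq N$. Write $y-y'=-\delta y_0$. Then $y'/b$ is a convex combination of $y/a$ and $y_0$. Hence $y\in aJ$ already implies $y'\in bJ$, and
\[
\phi_a(y)-\phi_b(y')\geq-\delta\phi(y_0)\geq-C_0
\]
on the support of the integrand. So $e^{-C_0s}\cL_N(s)$ is bounded and holomorphic in the right half-plane.

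Write $\chi(x)=\int\hat\chi(\xi)e^{\ii\xi x}d\xi$. For $\tau>0$,
\[
\cL_N(\ii\tau)=\int\hat\chi(\xi)\,W_a^N(\tau,\xi/\tau)\,\overline{W_b^N(\tau,\xi/\tau)}\,d\xi.
\]
By \eqref{Wbound} this is $O(1+\tau^{-4})$ uniformly in $N$, and it converges to the same expression without truncation. Negative $\tau$ are handled by conjugation. Thus the functions $(s/(1+s))^4e^{-C_0s}\cL_N(s)$ are uniformly bounded in the half-plane. By the Poisson formula they converge to a bounded holomorphic function whose boundary values are the pointwise limits.

Let $\cL=\lim\cL_N$, and define $\cL'$ in the same way from $a'$ and $b'$. A bounded holomorphic function whose boundary values vanish on a set of positive measure is zero. So, if \eqref{identity} holds on a set of positive measure, then
\begin{equation}\label{equalareas}
\cL(1)=c\,\cL'(1).
\end{equation}
By monotone convergence, $\cL(1)$ and $\cL'(1)$ are the untruncated double integrals. They are finite and positive.

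Fix $y_0$ and write $y=ay_0+z$, $y'=by_0+z$. Put $\beta(z)=z\phi'(y_0+z)-\phi(y_0+z)+\phi(y_0)$. This function is non-decreasing in $|z|$ on each side of $0$. We have
\[
\phi_a(y)-\phi_b(y')=-\delta\phi(y_0)+\Psi(z),\qquad\Psi(z)=\int_a^b\beta(z/\theta)\,d\theta.
\]
Let $\Psi_1$ be the corresponding function for $a'$ and $b'$, and let $\kappa=b'/b>1$. For $\theta\in[a,b]$ we have $\theta+a'-a\geq\kappa\theta$. So $\kappa z$ is in the domain of $\Psi_1$ whenever $z$ is in that of $\Psi$, and $\Psi_1(\kappa z)\leq\Psi(z)$. Hence $\int e^{-\Psi_1}\geq\kappa\int e^{-\Psi}$ for every $y_0$. This gives $\cL'(1)\geq\kappa\cL(1)$, which contradicts \eqref{equalareas}.

\emph{Case $\delta=0$.} Now \eqref{identity} implies $|W_a|=|W_{a'}|$. We show that this fails for every $\tau$. Take $L^2$ norms with respect to $\tau\,d\eta/2\pi$. Let $V_N$ be the part of the integral $W_a$ over $\{|\phi_a'|\leq N\}$, and let $N>d>0$. By Plancherel's theorem,
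\[
\|V_{N-d}\|^2=a\,m(N-d),\qquad\|V_{N+d}-V_{N-d}\|^2=a\bigl(m(N+d)-m(N-d)\bigr).
\]
By van der Corput's lemma, the norm of $W_a-V_{N+d}$ on $[-N,N]$ and the norm of $V_{N-d}$ outside $[-N,N]$ are both $O(d^{-1/2})$.

By \eqref{growth}, for every $d$ there is $N>2d$ with $m(N+d)\leq(1+1/d)\,m(N-d)$. For this choice,
\[
\|W_a\|^2_{L^2[-N,N]}\big/m(N-d)\to a\quad\text{as }d\to\infty.
\]
The same holds for $a'$, and $a\neq a'$.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{sec_main}
We first prove Theorem~\ref{primes}. Suppose it is false. After cancelling translates, we obtain a non-empty relation \eqref{relation} among prime sets, no two of which are translates, with all $q_j\neq0$. By Proposition~\ref{polygons} we may assume that $C_1$ is neither a polygon nor a segment.

Put $w=w_{C_1}$. Let $\cI$ be the set of indices $j$ with $w_{C_j}=\lambda_jw$ for some constant $\lambda_j$. For $j\in\cI$, the body $C_j$ is not a polygon. Fix $u^*\in\supp S_{DC_1}$. Define the \emph{height} of a sheet $\gamma$ of such a body by $\hgt\gamma=w(u^*)\im z_\gamma(u^*)$. By Lemma~\ref{strips}, uniformly in $u$ and $\gamma$,
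\begin{equation}\label{height}
w(u)\im z_\gamma(u)=\hgt\gamma+O(1).
\end{equation}
Call $\gamma$ \emph{exceptional} if $F_{C_l}$ vanishes on it for some $l\notin\cI$.

\begin{claim}\label{claim1}
For each $j\in\cI$, the indices of the exceptional sheets of $C_j$ have logarithmic density zero. If $\gamma$ is not exceptional, the sum of the $q_j$ over those $j\in\cI$ for which $\gamma$ is a sheet of $C_j$ is zero.
\end{claim}

\begin{proof}
For all but countably many directions $u$, a function $F_{C_l}$ vanishes at $z_\gamma(u)u$ only if it vanishes on $\gamma$. Restricting \eqref{relation} to such a line $\C u$ gives the second assertion.

Fix $j\in\cI$ and $l\notin\cI$. Let $\Sigma$ be the set of indices of the sheets of $C_j$ on which $F_{C_l}$ vanishes. Suppose first that $C_l$ is neither a polygon nor a segment. If $k\in\Sigma$, the $k$-th sheet of $C_j$ is the $k'$-th sheet of $C_l$ for some $k'$. Lemma~\ref{strips} then gives $w_{C_l}/w_{C_j}=k'/k+O(1/k)$ in all directions. As $l\notin\cI$, the set $\Sigma$ is finite.

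Now let $C_l$ be a polygon or a segment, and let $\cX$ be the common factor of $F_{C_j}$ and $F_{C_l}$. Near a sheet, the zero set of $F_{C_j}$ is a smooth complex curve. So the sheets with index in $\Sigma$ lie in $\cX$. By \eqref{count} and Lemma~\ref{strips}, for all but countably many $u\in S^1$,
\[
N_\cX(u,t)=2\,\#\{k\in\Sigma:k\leq w_{C_j}(u)t/2\pi\}+o(t).
\]
Suppose $\Sigma$ has logarithmic density $\rho>0$ along some sequence. Lemma~\ref{factors} gives a summand $C_\cX$ of $C_l$ with $w_{C_\cX}=\rho\,w_{C_j}$. Then $\rho DC_j$ is a summand of $DC_l$, so $C_j$ is a polygon. This is false.
\end{proof}

\begin{claim}\label{claim2}
There are $L>0$, distinct indices $j_0,\dots,j_p\in\cI$ with $p\geq1$ and $\lambda_{j_0}=\lambda_{j_p}$, and a set $\cT\subset(0,\infty)$ of positive upper density, with the following property. For $T\in\cT$ and $1\leq k\leq p$, the bodies $C_{j_{k-1}}$ and $C_{j_k}$ have a common sheet $\gamma_k(T)$ with height in $[T,T+L]$.
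\end{claim}

\begin{proof}
Fix $L$. By Claim~\ref{claim1} and Lemmas~\ref{progression} and~\ref{density}, two things hold for all $T$ outside a set of logarithmic density zero. The window $[T,T+L]$ contains the height of no exceptional sheet. For each $j\in\cI$, the heights of the sheets of $C_j$ in the window are within $1/L$ of an arithmetic progression of step $2\pi/\lambda_j$.

For such a $T$, join two indices of $\cI$ when the corresponding bodies have a common sheet in the window. Let $\mathcal C$ be a connected component of this graph, and put $\lambda_*=\min_{j\in\mathcal C}\lambda_j$. By Claim~\ref{claim1},
\[
\sum_{j\in\mathcal C}q_j\sum_\gamma e^{\ii\lambda_*\hgt\gamma}=0,
\]
where the inner sum runs over the sheets of $C_j$ in the window. The inner sum is $O(1)$ if $\lambda_j>\lambda_*$, and has modulus $\lambda_*L/2\pi+O(1)$ if $\lambda_j=\lambda_*$. The constants do not depend on $L$.

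So, if $L$ is large enough, $\lambda_*$ is attained by at least two indices of $\mathcal C$. Join them by a simple path. There are finitely many paths, so one of them occurs for a set of $T$ of positive upper density.
\end{proof}

For $0<k<p$, both $\gamma_k(T)$ and $\gamma_{k+1}(T)$ are sheets of $C_{j_k}$, and their indices differ by a bounded integer. Shrinking $\cT$, we may assume that these integers do not depend on $T$. From now on $j$ ranges over $j_0,\dots,j_p$, and $\lambda=\lambda_{j_0}=\lambda_{j_p}$.

The bodies $C_{j_0}$ and $C_{j_p}$ are not translates. After a rotation, the difference of their support functions is not linear in any neighbourhood of $(0,1)$. Put $H_j^\pm(v)=h_{C_j}(\pm(v,1))$. Let $S$ be the second derivative of $w(v,1)$, as a measure restricted to $[-2,2]$. Since $H_j^++H_j^-=\lambda_jw(\cdot,1)$, on $[-2,2]$ we have
\[
(H_j^+)''=\theta_jS,\qquad(H_j^-)''=(\lambda_j-\theta_j)S,\qquad0\leq\theta_j\leq\lambda_j.
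\]
Moreover $\theta_{j_0}\neq\theta_{j_p}$ on a subset of $(-1,1)$ of positive $S$-measure.

Write $I(v,r)=[v-r,v+r]$. The theorems of Lebesgue, Lusin and Egorov give a compact set $B\subset(-1,1)\cap\supp S$ with $S(B)>0$, on which the $\theta_j$ are continuous and $\theta_{j_0}\neq\theta_{j_p}$, and such that
\begin{equation}\label{lebesgue}
\sup_{v\in B}\frac1{S(I(v,r))}\int_{I(v,r)}|\theta_j-\theta_j(v)|\,dS\to0\quad\text{as }r\to0.
\end{equation}

\begin{claim}\label{claim3}
There is $\Lambda$ such that, for every $R>0$, we can choose $v\in B$ and $r>0$ with
\[
Rr\,S(I(v,r))\geq1,\qquad Rr\,S(I(v,Mr))\leq\Lambda M^2\quad(M=1,2,4,\dots).
\]
Moreover $r\to0$ as $R\to\infty$.
\end{claim}

\begin{proof}
Put $r(v)=\sup\{r:Rr\,S(I(v,r))\leq1\}$. The interval of centre $v$ and radius $r(v)$ has measure at least $1/(Rr(v))$ if it is closed, and at most $1/(Rr(v))$ if it is open. We have $r(v)\geq1/(R\,S(\R))$. Also $r(v)\to0$ uniformly on $B$ as $R\to\infty$, since $B$ is a compact subset of $\supp S$.

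Fix $M$. Call $v\in B$ \emph{bad} if $I_v=I(v,Mr(v))$ has measure greater than $\Lambda M^2/(Rr(v))$. Choose a bad point $v_1$ at which $r$ is at most twice its infimum over the bad points. Discard all bad $v$ for which $I_v$ meets $I_{v_1}$, and repeat. The process stops, and it yields disjoint intervals $I_{v_\alpha}$. Put $r_\alpha=r(v_\alpha)$.

The points discarded at step $\alpha$ have $r(v)\geq r_\alpha/2$. For $k\geq0$, those with $2^{k-1}r_\alpha\leq r(v)<2^kr_\alpha$ lie within $2^{k+1}Mr_\alpha$ of $v_\alpha$. They are covered by at most $9M$ half-open intervals of length $2^{k-1}r_\alpha$, each containing one of them. Each such interval has measure at most $2^{1-k}/(Rr_\alpha)$. So the points discarded at step $\alpha$ have measure at most
\[
\frac{36M}{Rr_\alpha}\leq\frac{36\,S(I_{v_\alpha})}{\Lambda M}.
\]
Summing over $\alpha$ and $M$, the points that are bad for some $M$ have measure at most $72S(\R)/\Lambda$. This is less than $S(B)$ when $\Lambda$ is large.
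\end{proof}

Choose $\varepsilon>0$ and $R_\nu\to\infty$ such that $\cT\cap[R_\nu,2R_\nu]$ has measure at least $\varepsilon R_\nu$. Let $v_\nu$ and $r_\nu$ be given by Claim~\ref{claim3}. Passing to a subsequence, we may assume that $v_\nu\to v_\infty\in B$, and that the functions $\eta\mapsto R_\nu w(v_\nu+r_\nu\eta,1)$ converge locally uniformly, modulo affine functions, to a convex function $\psi$. By Claim~\ref{claim3}, $\psi$ is not affine and satisfies \eqref{growth}. Put $a_j=\theta_j(v_\infty)$. By \eqref{lebesgue}, modulo affine functions,
\begin{equation}\label{blowup}
R_\nu H^+_j(v_\nu+r_\nu\eta)\to a_j\psi(\eta),\qquad R_\nu H^-_j(v_\nu+r_\nu\eta)\to(\lambda_j-a_j)\psi(\eta).
\end{equation}
Let $E_j$ be the function \eqref{defE} of $C_j$.

\begin{claim}\label{claim4}
Fix $\eta\in\R$, put $u_\nu=(v_\nu+r_\nu\eta,1)$, and let $\tau_\nu/R_\nu\to\tau>0$. Then
\[
r_\nu E_j(\ii\tau_\nu,u_\nu)\to\ii\tau e^{-\ii\tau a_j\psi(\eta)}W_{a_j}(\tau,\eta).
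\]
The same holds for $-u_\nu$, with $\lambda_j-a_j$ in place of $a_j$.
\end{claim}

\begin{proof}
Let $u=(v,1)$. Then $\ell_u(t)$ is the length of the projection on the first axis of the chord of $C_j$ at depth $t$. By convex duality, the projection of the whole cap of depth $t$ has length
\[
\omega(t)=\sum_\pm\inf_{p>0}\frac{H_j^+(v\pm p)-H_j^+(v)+t}{p}.
\]
Every point of the cap can be moved to depth $t$, towards a point of $(C_j)_{-u}$, by a displacement $O(t)$. Hence $\ell_u^\uparrow(t)=\omega(t)+O(t)$.

Put $\ell_\nu(t)=R_\nu r_\nu\,\ell^\uparrow_{u_\nu}(t/R_\nu)$. By \eqref{blowup} and \eqref{ellbar}, $\ell_\nu(t)\to\ell_{a_j,\eta}(t)$ for every $t>0$. To see that the infima converge, note that small $p$ play no role. Also, by monotonicity of difference quotients, restricting to $p\leq M$ changes each infimum by at most $t/M$.

With $\tau_\nu'=\tau_\nu/R_\nu$ we have
\[
r_\nu E_j(\ii\tau_\nu,u_\nu)=\ii\tau_\nu'\int_{[0,\infty)}e^{-\ii\tau'_\nu t}\,d\ell_\nu(t).
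\]
Since $\ell_\nu'$ is non-increasing, the integral over $t>M$ is $O(\ell_\nu(M)/M)$. This is small for large $M$ and $\nu$, because $\ell_{a_j,\eta}(M)=o(M)$. Now apply \eqref{Wchord}. For $-u_\nu$, replace $C_j$ by $-C_j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{primes}]
Consider the $\tau>0$ such that $T_\nu=\tau\,w(v_\infty,1)R_\nu$ belongs to $\cT$ for infinitely many $\nu$. By Fatou's lemma they form a set of positive measure. Fix such a $\tau$ and restrict to those $\nu$.

By Lemma~\ref{crucial}\eqref{cr1}, for $\eta$ outside a countable set we have $W_a(\tau,\eta)\neq0$ for each positive $a$ among the numbers $a_j$ and $\lambda_j-a_j$. Fix such an $\eta$. Define $u_\nu$ as in Claim~\ref{claim4}, and put $\tau_\nu=T_\nu/w(u_\nu)$. By \eqref{height}, the zeros $s_{k,\nu}=z_{\gamma_k(T_\nu)}(u_\nu)$ have imaginary part $\tau_\nu+O(1)$. By Claim~\ref{claim4}, and since $r_\nu\to0$, condition \eqref{large} holds for every body of the chain.

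Apply Lemma~\ref{progression}\eqref{pr1} to $C_{j_1},\dots,C_{j_{p-1}}$. It shows that $w(u_\nu)(s_{p,\nu}-s_{1,\nu})$ tends to a purely imaginary number, which depends only on the index differences fixed above. Hence
\[
e^{\lambda w(u_\nu)(s_{p,\nu}-s_{1,\nu})}\to c,
\]
where $|c|=1$ and $c$ depends on neither $\tau$ nor $\eta$.

Put $a=a_{j_0}$ and $a'=a_{j_p}$, so that $a\neq a'$. By Lemma~\ref{progression}\eqref{pr2} and Claim~\ref{claim4}, on the Riemann sphere,
\[
e^{\lambda w(u_\nu)s_{1,\nu}}\to e^{\ii\tau\lambda\psi(\eta)}\frac{\overline{W_{\lambda-a}}}{W_a},\qquad
e^{\lambda w(u_\nu)s_{p,\nu}}\to e^{\ii\tau\lambda\psi(\eta)}\frac{\overline{W_{\lambda-a'}}}{W_{a'}}.
\]
So the equality in \eqref{identity} holds for these $\eta$, and by continuity for all $\eta$. This happens for a set of $\tau$ of positive measure, contrary to Lemma~\ref{crucial}\eqref{cr2}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
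The uniform distribution on a parallelogram is the convolution of the uniform distributions on its sides. So Theorem~\ref{primes} shows that the first two conditions hold exactly when the normalized convolutions are translates of each other. The third condition says that the supports and the integrals agree. The last two assertions follow from the first two conditions.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{symmetry}]
The convolution is symmetric about a point exactly when it is a translate of $\one_{-K_1}*\dots*\one_{-K_m}$. By Theorem~\ref{main}, this means that reflection preserves the list of the $K_j$ up to translations.
\end{proof}

\section{Proof of Theorem~\ref{higher}}\label{sec_higher}
Let $K\subset\R^n$ be a convex body, and let $\varrho_K$ be the density of the absolutely continuous part of $S_K$. At almost every $u\in S^{n-1}$, the function $h_K$ is twice differentiable and $\varrho_K(u)$ is the determinant of its Hessian on $u^\perp$; see~\cite{Sc}. Put $p=(n+1)/2$ and, using the principal branch of $s^p$,
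\[
G_K(s,u)=(2\pi)^{(1-n)/2}s^pe^{-sh_K(u)}F_K(su).
\]
At such a $u$, the section of $K$ at depth $t$, rescaled by $t^{-1/2}$, converges to a possibly degenerate ellipsoid. Its volume is $2^{(n-1)/2}\sqrt{\varrho_K(u)}$ times that of the unit $(n-1)$-ball. Hence
\begin{equation}\label{realasymp}
G_K(s,u)\to\sqrt{\varrho_K(u)}\quad\text{as }s\to+\infty.
\end{equation}

Let $P_R(\tau)=R/(\pi(R^2+\tau^2))$ and $\epsilon(\tau)=e^{\ii\pi p\operatorname{sgn}\tau}e^{-\ii\tau w_K(u)}$. Define
\[
\Err_R(u)=\int_\R\Bigl|G_K(\ii\tau,u)-\sqrt{\varrho_K(u)}-\sqrt{\varrho_K(-u)}\,\epsilon(\tau)\Bigr|^2P_R(\tau)\,d\tau.
\]
The next two lemmas replace the asymptotics of~\cite{Ko,Bsmooth}, which require smoothness, by a statement about most zeros.

\begin{lemma}\label{inmeasure}
For every convex body, $\Err_R\to0$ in measure on $S^{n-1}$ as $R\to\infty$.
\end{lemma}

\begin{proof}
Put $e_R(u)=\int|G_K(\ii\tau,u)|^2P_R\,d\tau$ and $\bar S=S_K+S_{-K}$. By Fourier inversion,
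\[
R\bigl(g_{K,K}(0)-g_{K,K}(x/R)\bigr)=\frac1{2\pi}\int_{S^{n-1}}\int_0^\infty|G_K(\ii R\tau,u)|^2\,\frac{1-\cos(\tau u\cdot x)}{\tau^2}\,d\tau\,du.
\]
By Matheron's formula~\cite{Ma} and Cauchy's projection formula, the left side tends to $\frac14\int|u\cdot x|\,d\bar S(u)$. This equals the right side with $|G_K|^2du$ replaced by $d\bar S$.

Both expressions are L\'evy--Khinchin representations without Gaussian part. By the continuity theorem for them~\cite[Th.~8.7]{Sa}, the L\'evy measures, weighted by $\tau^2/(1+\tau^2)$, converge weakly, with no loss of mass at $0$ or at infinity. Therefore
\begin{equation}\label{energy}
e_R(u)\,du\to\bar S\quad\text{weakly}.
\end{equation}

For almost every $u$, $e_R(u)$ is finite. Then $G_K(\cdot,u)$, which grows polynomially in the right half-plane, is the Poisson integral of its boundary values. Moreover $G_K(\ii\tau,u)=\epsilon(\tau)G_K(-\ii\tau,-u)$. So the scalar products of $G_K(\ii\tau,u)$ with $1$ and with $\epsilon$ in $L^2(P_R\,d\tau)$ are $G_K(R,u)$ and $G_K(R,-u)$. The scalar product of $1$ and $\epsilon$ tends to $0$. By \eqref{realasymp},
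\[
\Err_R(u)=e_R(u)-\varrho_K(u)-\varrho_K(-u)+o(1)\quad\text{for almost every }u.
\]

Given a sequence $R\to\infty$, choose a compact $Q\subset S^{n-1}$ of nearly full measure on which the $o(1)$ is uniform and $\bar S$ has no singular part. By \eqref{energy}, $\limsup\int_Qe_R\leq\bar S(Q)$. Hence $\int_Q\Err_R\to0$.
\end{proof}

For curved $K$ put
\[
\rho_K(u)=\frac1{2w_K(u)}\log\frac{\varrho_K(-u)}{\varrho_K(u)},\qquad s_k(u)=\rho_K(u)+\frac{\pi\ii(2k+p-1)}{w_K(u)}.
\]

\begin{lemma}\label{mostzeros}
Suppose that $\varrho_K(\pm u)>0$ and that $\Err_R(u)\to0$ along a sequence $R\to\infty$. Consider the zeros of $F_K(su)$ and the points $s_k(u)$ in the region $\{\im s>0,\ R<|s|\leq2R\}$. After $o(R)$ of each are discarded, they can be matched one to one at distances $o(1)$.
\end{lemma}

\begin{proof}
The $s_k(u)$ are the zeros of
\[
G_0(s)=\sqrt{\varrho_K(u)}+\sqrt{\varrho_K(-u)}\,e^{\ii\pi p}e^{-sw_K(u)}.
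\]
Fix $M$, and let $0<\sigma\leq M$ and $R/2\leq\tau\leq3R$. Up to $O(1/R)$, the difference $(G_K-G_0)(\sigma+\ii\tau)$ is the convolution of $P_\sigma$ with the error term in the definition of $\Err_R$. On this range of $\tau$ we have $1\leq CRP_R$, and $P_\sigma*P_R\leq CP_R$. So the integral of $|G_K-G_0|^2$ over this rectangle is $o(R)$. Replacing $u$ by $-u$ gives the same for $-M\leq\sigma<0$.

By the sub-mean value property, $G_K-G_0$ is uniformly $o(1)$ on the unit discs around all but $o(R)$ of the $s_k(u)$. Rouch\'e's theorem gives a zero near each of these points. By \eqref{count} there are only $o(R)$ other zeros.
\end{proof}

Call two curved bodies \emph{related} if $w_K/w_{K'}$ is a rational constant and $\rho_K=\rho_{K'}$ almost everywhere. This is an equivalence relation.

\begin{lemma}\label{related}
If $K$ and $K'$ are curved and the common factor $\cX$ of $F_K$ and $F_{K'}$ is not negligible, then $K$ and $K'$ are related.
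\end{lemma}

\begin{proof}
Lemma~\ref{factors} gives a sequence $T_k$ for which $C_\cX$ is not a point. Thus $w_{C_\cX}(u)>0$ for almost every $u$. Take averages over $R\in[1,T_k]$ with respect to $dR/R$. The average of the bounded function $(N_\cX(u,2R)-N_\cX(u,R))/R$ tends to $w_{C_\cX}(u)/\pi$. By Lemma~\ref{inmeasure}, after passing to a subsequence, the average of $\min\{1,\Err_R(u)\}$ tends to $0$ for almost every $u$ and for both bodies.

So, for almost every $u$, there is a sequence $R\to\infty$ along which Lemma~\ref{mostzeros} applies to both bodies, and along which they have at least $c(u)R$ common zeros in the region, with $c(u)>0$. Hence a positive proportion of the points of the first progression are within $o(1)$ of points of the second. This gives $\rho_K(u)=\rho_{K'}(u)$.

Two of these points are at bounded distance from each other. So $k/w_K(u)=k'/w_{K'}(u)$ for some positive integers $k$ and $k'$. The Lipschitz function $w_K/w_{K'}$ is thus rational almost everywhere. Its gradient vanishes almost everywhere, so it is constant.
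\end{proof}

\begin{proof}[Proof of Theorem~\ref{higher}]
Comparing supports gives $\sum h_{K_j}=\sum h_{K_j'}$. Hence $\prod G_{K_j}=\prod G_{K_j'}$, and by \eqref{realasymp},
\begin{equation}\label{product}
\prod\varrho_{K_j}=\prod\varrho_{K'_j}\quad\text{almost everywhere}.
\end{equation}
So all the $K'_j$ are curved.

Write the identity as a relation \eqref{relation} among the $2m$ bodies, with $q_j=\pm1$. Let $\cI$ be a class of related bodies, with widths $\lambda_jw$. The divisor
\[
\mathcal Z=\sum_{j\in\cI}q_j\dv F_{C_j}=-\sum_{l\notin\cI}q_l\dv F_{C_l}
\]
is bounded in absolute value by a multiple of the sum of the common factors of $F_{C_j}$ and $F_{C_l}$, over $j\in\cI$ and $l\notin\cI$. These are negligible by Lemma~\ref{related}.

Averaging as in that lemma, we find a typical $u$ and a sequence $R\to\infty$ along which Lemma~\ref{mostzeros} applies to all the bodies, while $\mathcal Z$ has only $o(R)$ points in the region. Bodies in $\cI$ with the same $\lambda_j$ have the same progression.

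Suppose that $\sum_{\lambda_j=\lambda}q_j\neq0$ for some $\lambda$, and take the least such $\lambda$. Sum the function $e^{\ii\lambda w(u)\im s}$ over the points of $\mathcal Z$ in the region, with their multiplicities. The progressions with $\lambda_j<\lambda$ cancel. Those with $\lambda_j>\lambda$ contribute $O(1)$. On the progression with $\lambda_j=\lambda$ the function is constant, so the total has order $R$. This is a contradiction. Hence, after a reordering,
\begin{equation}\label{matched}
w_{K_j'}=w_{K_j}\quad\text{and}\quad\rho_{K_j'}=\rho_{K_j}\ \text{almost everywhere},\qquad j=1,\dots,m.
\end{equation}

\emph{Case~\eqref{h1}.} The class of $K_j$ consists of $K_j$ and $K_j'$ only. So $\dv F_{K_j}=\cX+\cY$ and $\dv F_{K_j'}=\cX+\cY'$, where $\cX$ is the common factor and $\cY$, $\cY'$ are negligible. By Lemma~\ref{factors}, both bodies are translates of $C_\cX$.

In the other two cases, $K_j'$ is a summand of $\sum K_l$, whose support function is $C^2$ away from the origin. So $h_{K_j'}$ has bounded second derivatives near $S^{n-1}$, and $S_{K_j'}$ is absolutely continuous. By \eqref{product}, the eigenvalues of the Hessian of $h_{K_j'}$ on $u^\perp$ are also bounded away from zero.

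\emph{Case~\eqref{h3}.} By \eqref{matched}, $S_{K_j'}$ is even. So $K_j'$ is centrally symmetric, and it has the same widths as $K_j$.

\emph{Case~\eqref{h2}.} By \eqref{matched}, $f=h_{K_j'}-h_{K_j}$ is odd. Regard Hessians as operators on $u^\perp$, and put
\[
a(u)=\int_0^1\bigl(D^2h_{K_j}(u)+tD^2f(u)\bigr)^{-1}dt.
\]
Then $\log\varrho_{K'_j}(u)-\log\varrho_{K_j}(u)=\operatorname{tr}(a(u)D^2f(u))$. By \eqref{matched} the left side is even, while $D^2f$ is odd. Since $D^2f(u)u=0$, we obtain
\[
\operatorname{tr}\bigl((a(u)+a(-u)+u\otimes u)\,D^2f(u)\bigr)=0\quad\text{almost everywhere}.
\]
Extend the coefficients to $\R^3$ by homogeneity of degree zero. They are measurable, bounded and uniformly elliptic, and $f\in W^{2,2}_{\rm loc}(\R^3)$ is positively homogeneous of degree one. Han, Nadirashvili and Yuan~\cite[Th.~1.1]{HNY} proved that every such solution in $\R^3$ is linear. Hence $K_j'$ is a translate of $K_j$.
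\end{proof}

\end{document}
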